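# Gradient Hölder continuity for parabolic double phase and generalized Orlicz equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded weak solutions of the parabolic double phase equation have a locally Hölder continuous spatial gradient in the sharp range $1<p\le q\le p+\alpha$. The modulating coefficient is $\alpha$-Hölder in space and merely measurable in time. This is a case of a Schauder theorem for generalized Orlicz growth. The main step is a De Giorgi–Nash theorem for such growth that does not distinguish degenerate from singular equations. In particular, it settles the open case $p<2<q$ of the Hwang–Lieberman theorem.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be open, let $\Omega_T=\Omega\times(0,T)$, and write $z=(x,t)$. The parabolic double phase equation is
$$\partial_tu=\operatorname{div}\big(|\nabla u|^{p-2}\nabla u+a(x,t)|\nabla u|^{q-2}\nabla u\big),\qquad a\ge0. \tag{1.1}$$
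In the stationary case, Colombo and Mingione [CM] proved that bounded minimizers have a Hölder continuous gradient if $a\in C^{0,\alpha}$ and $q\le p+\alpha$. We prove the parabolic counterpart.

**Theorem A.** *Let $0<\alpha\le1$ and $1<p\le q\le p+\alpha$. Let $a\ge0$ be bounded and measurable, with $\sup_t[a(\cdot,t)]_{C^{0,\alpha}(\Omega)}<\infty$. Let $u:\Omega_T\to\mathbb R$ be a bounded distributional solution of (1.1) with $|\nabla u|^p+a|\nabla u|^q\in L^1_{\rm loc}(\Omega_T)$. Then $u$ and $\nabla u$ are locally Hölder continuous in $\Omega_T$.*

The bound $p+\alpha$ cannot be replaced by $p+\alpha+\varepsilon$ for any $\varepsilon>0$, because the bounded discontinuous minimizers of [FMM] are stationary solutions.

### Previous results

For $a\equiv0$, the theory is due to DiBenedetto, Chen and Friedman; see [DiB]. For (1.1) and related equations, the best results we know are the following.

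* **Higher integrability** of $\nabla u$ was proved in [KKM] and extended to generalized Orlicz growth by Hästö and Ok [HO]. See [SS2, Oh1] for recent gap bounds.
* **Hölder continuity of $u$** was proved by Kim, Moring and Särkiö [KMS] for $2\le p<q\le p+\alpha$, $a\in C^{\alpha,\alpha/2}$ and $\nabla u\in L^q$. A larger class of coefficients is treated in [SS2], again for $p\ge2$. Continuity in some cases with $p<2<q$ is proved in [SV]. For Orlicz growth with measurable coefficients, Hwang and Lieberman [HL] proved Hölder continuity when $p\ge2$ or $q\le2$. The case $p<2<q$ was left open.
* **Gradient bounds** are known for coefficients with a spatial derivative; see [BDM, DF]. Sen and Siltakoski [SS1] reach $q\le p+1$ when $a$ is Lipschitz in $x$, and continuous and almost monotone in $t$.
* **Hölder continuity of $\nabla u$** was studied in [AGT] under an a priori gradient bound. Oh [Oh2] proved it for systems with $p\ge2$ when $a=a(t)$ is Hölder continuous and independent of $x$. Antonini [An] proved Schauder estimates when the growth is governed by one fixed Orlicz function; see [OSS] for autonomous systems. Antonini's theorem covers (1.1) when $\inf a>0$, but not the transition between the two phases.

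### General results

Fix $1<p\le q<\infty$ and $L\ge1$. Let $\varphi:\Omega_T\times[0,\infty)\to[0,\infty)$ be a Borel function with
$$L^{-1}\le\varphi(z,1)\le L,\qquad c^p\varphi(z,s)\le\varphi(z,cs)\le c^q\varphi(z,s)\quad(c\ge1,\ s\ge0). \tag{G}$$
Up to equivalence, these are the conditions (A0), (aInc)$_p$ and (aDec)$_q$ of [HO]. Put $g(z,s)=\varphi(z,s)/s$ and $g(z,0)=0$. We use a comparison condition **in space only**:
$$\varphi(x,t,s)\le L\varphi(y,t,s)\qquad\text{whenever }1\le s\le|x-y|^{-1}. \tag{A1}$$
A function $u$ has *finite energy* if it has a weak spatial gradient with $\varphi(\cdot,|\nabla u|)\in L^1_{\rm loc}$. For $0<d<1$ let
$$D_d=\{(x,t)\in\Omega_T:\operatorname{dist}(x,\partial\Omega)>d,\ t>d\}.$$

**Theorem B.** *Assume (G) and (A1). Let $u$ be bounded and of finite energy. Suppose that $\partial_tu=\operatorname{div}F$ in distributions, where the measurable field $F$ satisfies*
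$$F\cdot\nabla u\ge L^{-1}\varphi(z,|\nabla u|)-L,\qquad |F|\le L\big(g(z,|\nabla u|)+1\big). \tag{S}$$
*Then $\|u\|_{C^{0,\gamma_0}(D_d)}\le C$. Here $\gamma_0>0$ depends only on $n,p,q,L$, and $C$ depends also on $d$ and $\|u\|_\infty$.*

Next let $A(z,\xi)$ be a Borel vector field, of class $C^2$ in $\xi\ne0$, with $A(z,0)=0$. For $s=|\xi|>0$ and $e\in\mathbb R^n$, assume
$$|A|+s|D_\xi A|+s^2|D_\xi^2A|\le Lg(z,s),\qquad D_\xi A\,e\cdot e\ge L^{-1}\frac{g(z,s)}s|e|^2. \tag{E}$$
Write $\langle s\rangle=\max\{s,1/s\}$ and fix $\alpha\in(0,1]$. For $0<\delta\le1$, condition $(\mathrm H_\delta)$ says that whenever $\vartheta:=\delta|x-y|\langle s\rangle\le1$,
$$\varphi(x,t,s)\le L\varphi(y,t,s),\qquad |A(x,t,\xi)-A(y,t,\xi)|\le L\vartheta^\alpha g(y,t,s).$$
This condition becomes stronger as $\delta$ decreases, and it implies (A1).

**Theorem C.** *Assume (G), (E) and $(\mathrm H_1)$. Let $u$ be a bounded finite energy solution of $\partial_tu=\operatorname{div}A(z,\nabla u)$. Then $\|\nabla u\|_{C^{0,\gamma}(D_d)}\le C$. Here $\gamma>0$ depends only on $n,p,q,L,\alpha$, and $C$ depends also on $d$ and $\|u\|_\infty$.*

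**Theorem A follows** by taking $\varphi=s^p+a(z)s^q$. We may assume that $a$ is Borel. Conditions (G) and (E) are immediate. Since $0\le q-p\le\alpha$,
$$|a(x,t)-a(y,t)|s^q\le C\big(|x-y|\langle s\rangle\big)^\alpha s^p,$$
which gives $(\mathrm H_1)$.

The theorems also apply to $\varphi=s^{p(x,t)}$ with $1<\inf p\le\sup p<\infty$. Theorem B needs $p(x,t)$ to be log-Hölder in $x$, and Theorem C needs it to be Hölder in $x$, uniformly in $t$. In both cases it may be merely measurable in $t$. The gradient result of [BD], which covers systems, assumes Hölder continuity in both variables.

We treat only scalar equations and bounded solutions. Boundedness can fail for $p$ near $1$ even if $a\equiv0$ [DiB]. See [KO] for conditions under which it is automatic.

### Method

The key idea of Hästö and Ok [HO] is never to separate the phases, or the singular and degenerate cases. Instead, $\varphi$ itself determines the intrinsic cylinder. An (A1) condition makes $\varphi$ effectively autonomous on that cylinder, and also justifies mollification in the natural energy space.

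We use this idea infinitesimally: $\varphi$ determines an intrinsic *clock*, through an ordinary differential equation. Only the spatial part of (A1) is then needed. The truncation level decays exponentially in this clock, which for $\varphi=s^p$ corresponds to the changes of variables in [DGV]. The moving level produces a double-well term in the energy inequality. We keep this term, and it forces positivity to spread, for all exponents at once.

Theorem C then follows from a compactness argument in the style of [Ca]. Theorem B supplies the compactness twice, the second time for a shifted function $\varphi$.

**Notation.** We write $Q_r=B_r\times(-r^2,0)$. Constants $c,C$ depend only on $n,p,q,L,\alpha$ unless stated otherwise.

## 2. A chain rule

Considering $\tau\le\varepsilon s$ and $\tau>\varepsilon s$ separately gives Young's inequality
$$g(z,s)\tau\le\varepsilon\varphi(z,s)+\max\{\varepsilon^{1-p},\varepsilon^{1-q}\}\varphi(z,\tau)\qquad(\varepsilon>0). \tag{2.1}$$
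As in [BGS], we mollify in space only.

**Lemma 2.1.** *Assume (G) and (A1). Let $w$ be bounded and of finite energy. Suppose $\partial_tw=\operatorname{div}F$ with $|F|\le Cg(\cdot,G)$, where $G\ge0$ and $\varphi(\cdot,G)\in L^1_{\rm loc}$. Let $f\in C^1(\mathbb R)$ be piecewise quadratic, let $k(t)>0$ be Lipschitz, and put $V=w/k$. Let $\zeta$ be Lipschitz and vanish for $x$ outside a compact subset of $\Omega$. Then $t\mapsto\int f(V)\zeta\,dx$ has a locally absolutely continuous representative, and*
$$\frac d{dt}\int f(V)\zeta\,dx=\int\Big[f(V)\partial_t\zeta-\frac{k'}kVf'(V)\zeta-\frac1kF\cdot\nabla\big(f'(V)\zeta\big)\Big]dx. \tag{2.2}$$

*Proof.* Constants in this proof may depend on all the given functions. It suffices to prove the time-integrated identity for compactly supported $\zeta$. Let a subscript $\varepsilon$ denote spatial mollification. We claim that every bounded $v$ of finite energy satisfies
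$$\varphi(z,|\nabla v_\varepsilon|)\le C(\|v\|_\infty)\big(1+[\varphi(\cdot,|\nabla v|)]_\varepsilon\big). \tag{2.3}$$
Indeed, $s=|\nabla v_\varepsilon(z)|\le C/\varepsilon$. So (G) and (A1) give $\varphi(z,s)\le C(1+\varphi^-(s))$, where $\varphi^-=\inf_{y\in B_\varepsilon(x)}\varphi(y,t,\cdot)$. The function $\varphi^-$ is comparable to the convex function $\int_0^s\varphi^-(\tau)\,d\tau/\tau$. Jensen's inequality now gives (2.3).

Since $\partial_tw_\varepsilon=\operatorname{div}F_\varepsilon\in L^1_{\rm loc}$, the identity holds for $(w_\varepsilon,F_\varepsilon)$. Its flux term is
$$\iint F\cdot\nabla(\psi^\varepsilon)_\varepsilon,\qquad\psi^\varepsilon=k^{-1}f'(w_\varepsilon/k)\zeta.$$
The other terms converge by dominated convergence. The $\psi^\varepsilon$ are uniformly bounded, and $|\nabla\psi^\varepsilon|\le C(1+|\nabla w_\varepsilon|)$. Applying (2.3) twice, we get $\iint\varphi(z,|\nabla(\psi^\varepsilon)_\varepsilon|)\le C$. In particular, $\nabla(\psi^\varepsilon)_\varepsilon$ converges weakly in $L^p$ to $k^{-1}\nabla(f'(V)\zeta)$.

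On $\{G\le N\}$ the field $F$ is bounded, so this part of the flux term converges. By (2.1), for every $R\ge1$ the remaining part is at most
$$CR\iint_{\{G>N\}}\varphi(z,G)+CR^{1-p},$$
where the integral is over a fixed compact set. Let $N\to\infty$ and then $R\to\infty$. ∎

Take $k=1$, $f(V)=V^2$ and the $q$-th power of a cutoff, and use (2.1). If $u$ is as in Theorem B on $Q_1$ and $|u|\le1$, we obtain the Caccioppoli estimate
$$\iint_{Q_{1/2}}\varphi(z,|\nabla u|)\le C. \tag{2.4}$$

## 3. Proof of Theorem B

Fix $z_0=(x_0,t_0)$, and set $\varphi=s^p$ for $t\le0$. For a radius $r$ and a level $\omega$, define the clock rate
$$R_{r,\omega}(t)=\omega^{-2}\varphi(x_0,t,\omega/r)$$
and the intrinsic cylinder
$$Q(r,\omega)=B_r(x_0)\times\Big\{t<t_0:\int_t^{t_0}R_{r,\omega}<1\Big\}.$$
If $\varphi$ is independent of $t$, this is the lower half of an intrinsic cylinder of [HO]. By (G),
$$R_{r_1,\omega_1}\ge\frac{\omega r}{\omega_1r_1}R_{r,\omega}\qquad\text{if }\ \frac{\omega_1}{r_1}\ge\frac\omega r. \tag{3.1}$$
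Also, for $r\le\omega\le1$,
$$B_r(x_0)\times(t_0-L^{-1}r^{q+2},t_0)\subset Q(r,\omega)\subset B_r(x_0)\times(t_0-Lr,t_0). \tag{3.2}$$

Let $\mu$ be the probability measure on $B_1$ proportional to $(1-|y|)^q\,dy$. The next lemma is a form of De Giorgi's principle that Sobolev functions cannot jump.

**Lemma 3.1.** *For $0<\nu<1/2$ and $N>0$ there is $K_0=K_0(n,p,q,\nu,N)$ such that*
$$\int\big(|\nabla w|^p+K_0w(1-w)\big)\,d\mu\ge N$$
*for every $w\in W^{1,p}_{\rm loc}(B_1)$ with $0\le w\le1$ and $\nu\le\int w^2d\mu\le1-\nu$.*

*Proof.* Otherwise there is a sequence of such functions $w_j$, bounded in $W^{1,p}_{\rm loc}$, with $\int w_j(1-w_j)\,d\mu\to0$. Since $p>1$, a subsequence converges a.e. to a function in $W^{1,p}_{\rm loc}(B_1)$ with values in $\{0,1\}$. Such a function is constant. So $\int w_j^2d\mu$ tends to $0$ or $1$ along the subsequence, a contradiction. ∎

**Proposition 3.2.** *There is $\kappa=\kappa(n,p,q,L)\in(0,1/4)$ with the following property. Let $u$ be as in Theorem B. Suppose that $r\le\omega\le1$, $Q(r,\omega)\Subset\Omega_T$ and $\operatorname{osc}_{Q(r,\omega)}u\le\omega$. Put $r_1=\kappa^2r$ and $\omega_1=(1-\kappa/2)\omega$. Then*
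$$Q(r_1,\omega_1)\subset Q(r,\omega)\qquad\text{and}\qquad\operatorname{osc}_{Q(r_1,\omega_1)}u\le\omega_1.$$

*Proof.* We may assume $0\le u\le\omega$ in $Q(r,\omega)$. A number $K\ge1$ will be chosen in Step 4. **All constants $c,C$ in this proof are independent of $K$.** Put $\kappa=\frac12e^{-3K}$ and $\rho=\kappa r$.

*Step 1: the clock.* Solve backward from $t_0$ the equation
$$\sigma'(t)=R_{\rho,k(t)}(t),\qquad k(t)=\tfrac\omega2e^{-K\sigma(t)},\qquad\sigma(t_0)=3.$$
For $\sigma$ in a bounded interval, the right side is measurable in $t$, uniformly Lipschitz in $\sigma$, and between two positive constants. So there is a bi-Lipschitz solution $\sigma:[t_1,t_0]\to[0,3]$ with $\sigma(t_1)=0$. On this interval,
$$\kappa\omega\le k\le\omega/2,\qquad 1\le\omega/r\le\lambda(t):=k(t)/\rho\le1/\rho.$$
By (3.1), $\sigma'\ge(2/\kappa)R_{r,\omega}>3R_{r,\omega}$ and $R_{r_1,\omega_1}\ge\sigma'$. Therefore
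$$Q(r_1,\omega_1)\subset B_{\rho/4}(x_0)\times\{2<\sigma<3\}\subset B_\rho(x_0)\times(t_1,t_0)\subset Q(r,\omega). \tag{3.3}$$
By (A1), in $B_\rho(x_0)\times(t_1,t_0)$ we have
$$L^{-1}\sigma'\le k^{-2}\varphi(z,\lambda)\le L\sigma'. \tag{3.4}$$

*Step 2: the energy inequality.* We use the variables $y=(x-x_0)/\rho\in B_1$ and $\sigma\in(0,3)$. Set
$$w=(1-u/k)_+\in[0,1],\qquad w_l=(w-l)_+\quad(0\le l<1).$$
Let $\zeta(y,\sigma)\in[0,1]$ be Lipschitz and vanish for $|y|\ge1$. We claim that
$$\begin{aligned}\frac d{d\sigma}\int w_l^2\zeta^q\,dy&+\int\big(c|\nabla_yw_l|^p+2Kw_l(1-w)\big)\zeta^q\,dy\\&\le C\int_{\{w>l,\ \zeta>0\}}\big(1+|\nabla_y\zeta|^q+|\partial_\sigma\zeta|\big)\,dy.\end{aligned} \tag{3.5}$$

Apply (2.2) with $f(V)=(1-l-V)_+^2$ and the cutoff $\zeta^q$. Since $k'/k=-K\sigma'$, the second term on the right of (2.2) is $-2K\sigma'w_l(1-w)\zeta^q$. The third term vanishes outside $\{w>l,\ \zeta>0\}$. On that set it equals
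$$\frac2{k^2}\Big(-\zeta^qF\cdot\nabla u+qw_l\zeta^{q-1}\lambda F\cdot\nabla_y\zeta\Big).$$
Use (S), then (2.1) with $\varepsilon$ a small multiple of $\zeta$, and the bounds $1\le\lambda\le L\varphi(z,\lambda)$. They show that the bracket is at most
$$-c\,\zeta^q\varphi(z,|\nabla u|)+C\varphi(z,\lambda)\big(1+|\nabla_y\zeta|^q\big).$$
On the same set $|\nabla u|=\lambda|\nabla_yw_l|$, so (G) gives
$$\varphi(z,|\nabla u|)\ge\varphi(z,\lambda)\big(|\nabla_yw_l|^p-1\big).$$
Using (3.4) and dividing by $\sigma'$ proves (3.5).

*Step 3: De Giorgi iteration.* Let $E(\sigma)=\int w^2d\mu$, which is absolutely continuous on $[0,3]$ by Lemma 2.1. We show that there is $\nu\in(0,1/4)$, independent of $K$, such that
$$E\le\nu\text{ on }[1,3]\quad\Longrightarrow\quad w\le\tfrac12\text{ a.e. in }B_{1/4}\times(2,3). \tag{3.6}$$
For $j\ge0$ set
$$l_j=\tfrac12-2^{-j-2},\qquad U_j=B_{1/4+2^{-j-2}}\times(2-2^{-j},3),\qquad Y_j=|U_j\cap\{w>l_j\}|.$$
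Take $\zeta_j$ equal to $1$ on $U_{j+1}$ and to $0$ on $(B_1\times(0,3))\setminus U_j$, with derivatives bounded by $C2^j$. Drop the nonnegative term containing $K$ in (3.5), and integrate. For $v_j=w_{l_j}\zeta_j^q$ this gives
$$\sup_\sigma\int v_j^2+\iint|\nabla_yv_j|^p\le C2^{qj}Y_j.$$
The parabolic Sobolev inequality [DiB, Ch. I, Prop. 3.1] states that
$$\iint v_j^{p(n+2)/n}\le C\Big(\iint|\nabla_yv_j|^p\Big)\Big(\sup_\sigma\int v_j^2\Big)^{p/n}.$$
Since $v_j\ge2^{-j-3}$ on $U_{j+1}\cap\{w>l_{j+1}\}$, we get $Y_{j+1}\le C^{j+1}Y_j^{1+p/n}$. Hence $Y_j\to0$ if $Y_0$ is small enough. As $Y_0\le C\int_1^3E\,d\sigma$, this proves (3.6).

*Step 4: positivity spreads.* The function $\omega-u$ satisfies the same hypotheses as $u$, with the same clock. Let $\tilde w$ and $\tilde E$ be the corresponding quantities. Since $k\le\omega/2$, we have $w\tilde w=0$, and so $E+\tilde E\le1$ on $[0,3]$. Replacing $u$ by $\omega-u$ if necessary, we may assume $E(0)\le1/2$.

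With $l=0$ and $\zeta=(1-|y|)_+$, inequality (3.5) gives
$$E'(\sigma)\le C-\int\big(c|\nabla_yw|^p+2Kw(1-w)\big)\,d\mu .$$
By Lemma 3.1, we can now fix $K=K(n,p,q,L)$ so that
$$E'\le-1\quad\text{a.e. on }\{\nu\le E\le1-\nu\}.$$
Then $\min\{\max\{E,\nu\},1-\nu\}$ is nonincreasing and starts at a value at most $1/2$. It decreases at rate at least $1$ while it exceeds $\nu$. Thus $E\le\nu$ on $[1,3]$.

By (3.6) and (3.3), $u\ge k/2\ge\kappa\omega/2$ a.e. in $Q(r_1,\omega_1)$. This proves the proposition. ∎

*Proof of Theorem B.* Suppose first that $\operatorname{osc}u\le1$. For $z_0\in D_d$, iterate Proposition 3.2 from $r_0=d/(2L)$ and $\omega_0=1$. The condition $r\le\omega$ is preserved. With $r_j=\kappa^{2j}r_0$, (3.2) gives
$$\operatorname{osc}_{B_{r_j}(x_0)\times(t_0-L^{-1}r_j^{q+2},\,t_0)}u\le(1-\kappa/2)^j.$$
Given two nearby Lebesgue points in $D_d$, apply this with a vertex $z_0$ slightly later than both. This yields the Hölder estimate with $\gamma_0=\gamma_0(n,p,q,L)$.

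In general, $u/(1+2\|u\|_\infty)$ satisfies (S) with the same $\varphi$ and a larger $L$. The first case therefore gives a modulus of continuity for $u$. So there is $r_0$, depending also on $d$ and $\|u\|_\infty$, with $\operatorname{osc}_{Q(r_0,1)}u\le1$ for all $z_0\in D_d$. Start the iteration for $u$ from this radius. ∎

## 4. Proof of Theorem C

### 4.1. Scaling

Let $S=|\xi|+|\xi'|>0$. Integrating (E) along a segment gives the standard inequalities (cf. [DE])
$$\begin{aligned}(A(z,\xi)-A(z,\xi'))\cdot(\xi-\xi')&\ge c\,\frac{g(z,S)}S|\xi-\xi'|^2,\\ |A(z,\xi)-A(z,\xi')|&\le C\,\frac{g(z,S)}S|\xi-\xi'|.\end{aligned} \tag{4.1}$$
Here one uses (G) and the fact that $\int_0^1|\theta\xi+(1-\theta)\xi'|^md\theta\approx S^m$ for $m>-1$. In particular (S) holds, and Theorem B applies.

Let $\mathcal S(\delta)$ be the set of bounded finite energy solutions $v$ in $Q_1$, with $v(0,0)=0$, of some equation satisfying (G), (E), $(\mathrm H_\delta)$ and $\varphi(0,t,1)\equiv1$. Values at $t=0$ are defined by continuity, using Theorem B.

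Let $u$ solve an equation satisfying (G), (E) and $(\mathrm H_\delta)$ in the cylinder $Q(r,\lambda r)$ with vertex $z_0$. Put
$$x=x_0+ry,\qquad\sigma=-\int_t^{t_0}R_{r,\lambda r},\qquad u_{r,\lambda}(y,\sigma)=\frac{u(x,t)-u(z_0)}{\lambda r}.$$
The time change is bi-Lipschitz. The function $u_{r,\lambda}$ solves in $Q_1$ the equation with
$$\tilde\varphi(y,\sigma,s)=\frac{\varphi(x,t,\lambda s)}{\varphi(x_0,t,\lambda)},\qquad\tilde A(y,\sigma,\xi)=\frac{A(x,t,\lambda\xi)}{g(x_0,t,\lambda)}.$$
Since $\langle\lambda s\rangle\le\langle\lambda\rangle\langle s\rangle$, we obtain, with the same constant $L$,
$$u_{r,\lambda}\in\mathcal S\big(\delta r\langle\lambda\rangle\big)\qquad\text{if }\delta r\langle\lambda\rangle\le1. \tag{4.2}$$
Elements of $\mathcal S(\delta)$ are always rescaled at the origin. For them, $v_{r,1}(x,t)=v(rx,r^2t)/r$.

We use two elementary facts on a fixed cylinder.

**(F1)** A function with a given Hölder bound and a sufficiently small $L^1$ norm has a small supremum norm.

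**(F2)** If $\partial_tH=\operatorname{div}\Phi$ and $|\nabla H|+|\Phi|\le C$, then $[H]_{C^{0,1/2}}\le C'$. Indeed, testing with a bump function of radius $\ell$ near $x$ gives $|H(x,t)-H(x,t')|\le C'(\ell+|t-t'|/\ell)$.

### 4.2. Smooth equations independent of $x$

Put $b=\min\{1,p-1\}$. Call a smooth field $\mathcal B(t,\xi)$ *$\eta$-admissible* if it has the following two properties.

1. For $s=|\xi|\ge\eta$ there is a number $m=m(t,\xi)$ with
$$\min\{s^{p-2},s^{q-2}\}\le m\le1+\max\{s^{p-2},s^{q-2}\},$$
$$D_\xi\mathcal B\,e\cdot e\ge\Lambda^{-1}m|e|^2,\qquad|D_\xi\mathcal B|+s|D^2_\xi\mathcal B|\le\Lambda m.$$
2. For all $\xi,\xi'$, we have $|\mathcal B(t,\xi)-\mathcal B(t,\xi')|\le\Lambda(1+|\xi|+|\xi'|)^q|\xi-\xi'|^b$.

The constant $\Lambda=\Lambda(n,p,q,L)$ is fixed by the following construction. Let $A$ be as in the definition of $\mathcal S(\delta)$, and let $0<\eta<1$. Extend $A(0,t,\xi)$ periodically in $t$, and mollify it in $(t,\xi)$ with a product kernel of radius $\eta/2$. Call the result $A_\eta$. By (G), (E) and (4.1), the field
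$$\mathcal B(t,\xi)=A_\eta(t,\xi)+\eta\xi \tag{4.3}$$
is $\eta$-admissible. Here $m$ is $\eta$ plus the time mollification of $\varphi(0,t,s)/s^2$. Moreover, $D_\xi\mathcal B\ge\eta I$ everywhere.

Estimates like those of the next lemma are known; compare [An]. We give a short proof by Bernstein's method and the DiBenedetto–Friedman alternative, in a form close to [IJS].

**Lemma 4.1.** *There is $C_0\ge1$, and for each $\varepsilon\in(0,1)$ there are $\eta_0,\rho_0\in(0,1/4)$, with the following property. Let $\mathcal B$ be $\eta_0$-admissible. Let $h$ be a smooth solution of $\partial_th=\operatorname{div}\mathcal B(t,\nabla h)$ in $B_{1/2}\times(-\frac14,0]$ with $|h|\le1$. Then:*

*(a) $|\nabla h|\le C_0$ and $[h]_{C^{0,1/2}}\le C$ in $Q_{1/4}$.*

*(b) For some $\rho\in[\rho_0,\frac14]$ and $|\xi|\le C_0$, we have $|h-h(0,0)-\xi\cdot x|\le\varepsilon\rho/2$ in $Q_\rho$.*

*Proof.* (a) Write $s=|\nabla h|$ and $X=|D^2h|$, and define
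$$\mathcal L=\partial_t-\partial_{\xi_j}\mathcal B^i\,\partial_{ij}-\big(\partial_{\xi_j\xi_k}\mathcal B^i\,\partial_{ij}h\big)\partial_k,$$
with coefficients evaluated at $(t,\nabla h)$. Differentiating the equation gives $\mathcal L\partial_kh=0$. Where $s\ge1$, the drift of $\mathcal L$ is bounded by $CmX/s$, and hence
$$\mathcal L(s^2)\le-cmX^2,\qquad\mathcal L(h^2)\le CmX-cms^2.$$

Take a smooth cutoff $0\le\zeta\le1$ equal to $1$ on $Q_{1/4}$ and vanishing near the parabolic boundary of $Q_{3/8}$. On $\overline{Q_{3/8}}$ put
$$\Gamma=\max\zeta s,\qquad P=\zeta^2s^2+K\Gamma h^2,$$
with $K\ge1$ to be chosen. Suppose $\Gamma\ge2K$. At a maximum point of $P$,
$$\zeta^2s^2\ge\Gamma^2-K\Gamma\ge\Gamma^2/2.$$
So at this point $\zeta>0$, $s\ge1$, and
$$0\le\mathcal LP\le m\big[-c\zeta^2X^2+C\zeta sX+CK\Gamma X+Cs^2-cK\Gamma s^2\big]+C\zeta s^2.$$
Since $m\ge s^{p-2}\ge1/s$, the last term is at most $C\Gamma ms^2$. Absorb the terms linear in $X$ by Young's inequality, and divide by $ms^2$. This gives
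$$cK\Gamma\le C\Big(1+\Gamma+\frac{K^2\Gamma^2}{\zeta^2s^2}\Big)\le C(1+\Gamma+2K^2).$$
Choosing $K$ with $cK\ge2C$ bounds $\Gamma$. The Hölder bound follows from (F2), applied with the flux $\mathcal B(t,\nabla h)-\mathcal B(t,0)$.

(b) Call $\rho\le1/4$ *good* if the mean of $|\nabla h-\xi|$ over $Q_\rho$ is at most $\beta$ for some $|\xi|\le C_0$. Here $\beta\in(0,1)$ will be chosen in terms of $\varepsilon$.

Suppose $\rho$ is good. The function $H(x,t)=h(\rho x,\rho^2t)/\rho-\xi\cdot x$ satisfies $\partial_tH=\operatorname{div}\Phi$ in $Q_1$, with $|\nabla H|\le2C_0$ and $|\Phi|\le C|\nabla H|^b$. So its spatial mean against a fixed bump function varies in time by at most $C\beta^b$. By Poincaré's inequality, $H$ is within $C\beta^b$ of a constant in $L^1(Q_1)$. By (F2) and (F1), we can fix $\beta=\beta(\varepsilon)$ so that $\operatorname{osc}H\le\varepsilon/2$. Set $\eta_0=\beta/4$. It remains to find a good radius that is not too small.

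Suppose $\rho$ is not good, and let $M=\sup_{Q_\rho}|\nabla h|$. Then $\beta<M\le C_0$. For every unit vector $e$,
$$|\nabla h-Me|^2\le2M(M-\partial_eh).$$
Hence the function $W=\min\{M-\partial_eh,M/2\}\ge\frac14(M-\partial_eh)$ has mean at least $\beta^2/(8C_0)$ over $Q_\rho$.

The derivative $\partial_eh$ solves the linear divergence form equation with matrix $D_\xi\mathcal B(t,\nabla h)$. On $\{\partial_eh>M/2\}$ this matrix is bounded and elliptic, with constants depending on $\beta$. Replace it by the identity elsewhere. Then $W\ge0$ is a weak supersolution of a uniformly parabolic equation in $Q_\rho$.

For $\theta\in(0,1/4)$, the weak Harnack inequality [Tr] gives
$$\rho^{-n-2}\int_{-(1-\theta)\rho^2}^{-\theta\rho^2}\int_{B_{(1-\theta)\rho}}W\le C(\beta,\theta)\inf_{Q_{\theta\rho}}W.$$
Since $W\le C_0$, the left side is at least $c\beta^2$ for a small $\theta=\theta(\beta)$. As $e$ was arbitrary,
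$$\sup_{Q_{\theta\rho}}|\nabla h|\le M-c(\beta).$$
Such a drop can occur at most $C_0/c(\beta)$ times. So one of the radii $\theta^j/4$ with $0\le j\le C_0/c(\beta)+1$ is good. ∎

### 4.3. Reaching flatness

**Lemma 4.2.** *Let $\varepsilon\in(0,1)$, and let $\rho_0$ be as in Lemma 4.1. There is $\delta_0(\varepsilon)>0$ with the following property. If $v\in\mathcal S(\delta)$ with $\delta\le\delta_0$ and $|v|\le1$, then there are $\rho\in[\rho_0,\frac14]$ and $|\xi|\le C_0$ such that $|v-\xi\cdot x|\le\varepsilon\rho$ in $Q_\rho$.*

*Proof.* Let $\tau\in(0,1)$, to be chosen in terms of $\varepsilon$. Extend $v$ by $v(x,0)$ for $t>0$ and mollify. By Theorem B, this gives a smooth $\psi$ such that, on $\overline{Q_{1/2}}$,
$$|\psi|\le1,\qquad|\psi-v|\le\tau/2,\qquad|\partial_t\psi|+|\nabla\psi|+|D^2\psi|\le N=N(\tau).$$
Let $\mathcal B$ be the field (4.3), with $\eta\le\eta_0$.

*Step 1: a Lipschitz comparison function.* Put $\psi^\pm=\psi\pm M(\frac14-|x|^2)$, with $M\ge4N+16$. For $|x|\le\frac14$ we have $\pm\psi^\pm\ge1$. For $\frac14\le|x|\le\frac12$ we have $M/4\le|\nabla\psi^\pm|<2M$. There, if $M=M(\tau)$ is large,
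$$\pm\operatorname{div}\mathcal B(t,\nabla\psi^\pm)\le m(CN-cM)\le-c'M^{p-1}\le-N.$$
So $\psi^+$ is a supersolution and $\psi^-$ is a subsolution in this annulus. Note that $M$ does not depend on $\eta$.

We modify $\mathcal B$ for $|\xi|>2M$ by setting
$$\hat{\mathcal B}=\chi(\xi)A_\eta+\eta\xi+\nabla\Theta(\xi).$$
Here $\chi$ is a cutoff equal to $1$ on $B_{2M+1}$. The function $\Theta$ is smooth and convex, vanishes on $B_{2M}$, and has a bounded Hessian that is sufficiently large outside $B_{2M+1}$. Then $D_\xi\hat{\mathcal B}$ is bounded and at least $\eta I$.

By the classical theory of uniformly parabolic equations [LSU], the equation $\partial_th=\operatorname{div}\hat{\mathcal B}(t,\nabla h)$ has a weak solution in $Q_{1/2}$ with parabolic boundary values $\psi$. This solution is smooth in $B_{1/2}\times(-\frac14,0]$. The comparison principle gives
$$|h|\le1,\qquad|h-\psi|\le M(\tfrac14-|x|^2). \tag{4.4}$$

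For $e\in\mathbb R^n$, it follows that $|h(x+e,t)-h(x,t)|\le(M+N)|e|$ on the parabolic boundary of the common domain of these two solutions. By comparison, the same holds inside. Thus $|\nabla h|\le M+N<2M$ in $Q_{1/2}$. In particular, $h$ solves the equation with $\mathcal B$, and Lemma 4.1 applies to $h$.

*Step 2: $h$ is close to $v$.* Put $w=v-h$ and $U=Q_{1/2}\cap\{|w|>\tau\}$. The function $(|w|-\tau)_+$ vanishes near the lateral boundary, by (4.4). It tends to $0$ in $L^2$ at the initial time. Apply Lemma 2.1 with $k=1$, $f(w)=(|w|-\tau)_+^2$ and a spatial cutoff equal to $1$ on $U$. All terms are integrable by (2.4), and we get
$$\iint_U\big(A(z,\nabla v)-\mathcal B(t,\nabla h)\big)\cdot\nabla w\le0.$$
Let $\mathcal E=\|A(z,\nabla h)-\mathcal B(t,\nabla h)\|_{L^{p'}(Q_{1/2})}$. Since $\|\nabla w\|_{L^p(Q_{1/2})}\le C(\tau)$, it follows that
$$\iint_U\big(A(z,\nabla v)-A(z,\nabla h)\big)\cdot\nabla w\le C(\tau)\mathcal E.$$
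By (4.1), the integrand is nonnegative. Where $|\nabla w|\ge\tau$, it is at least $c(\tau)|\nabla w|$, because $\tau\le|\nabla v|+|\nabla h|\le|\nabla w|+4M$. Poincaré's inequality for $(|w|-\tau)_+$ now gives
$$\|w\|_{L^1(Q_{1/2})}\le C\tau+C(\tau)\mathcal E. \tag{4.5}$$

To estimate $\mathcal E$, suppose $2M\le\delta^{-1/2}$. Use (E) for $|\xi|\le\delta^{1/2}$ and $(\mathrm H_\delta)$ for larger $|\xi|$. This gives
$$\sup_{|\xi|\le2M}|A(x,t,\xi)-A(0,t,\xi)|\le C\delta^{(p-1)/2}+C(\tau)\delta^{\alpha/2}.$$
The maps $A(0,t,\cdot)$ are uniformly bounded and equicontinuous on bounded sets. Therefore $\sup_{|\xi|\le2M}|A(0,t,\xi)-\mathcal B(t,\xi)|\to0$ in $L^{p'}(dt)$ as $\eta\to0$.

Choose $\delta_0$ small in terms of $\tau$, and then choose $\eta$ small. The choice of $\eta$ may depend on $A$, since no constant depends on $\eta$. Then (4.5) gives $\|w\|_{L^1(Q_{1/2})}\le C\tau$.

By Theorem B and Lemma 4.1(a), $w$ has a Hölder bound in $Q_{1/4}$ that is independent of $\tau$. By (F1), we can fix $\tau=\tau(\varepsilon)$ so that $|w|\le\varepsilon\rho_0/4$ in $Q_{1/4}$. Lemma 4.1(b) completes the proof. ∎

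### 4.4. Improving flatness

**Lemma 4.3.** *There are $\theta,\varepsilon_0\in(0,1/4)$ and $C_1\ge1$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, $\delta^\alpha\le\varepsilon^2$ and $v\in\mathcal S(\delta)$. Suppose that $|v-\xi\cdot x|\le\varepsilon$ in $Q_1$, where $\frac18\le|\xi|\le C_0+1$. Then there is $\xi'$ with*
$$|\xi'-\xi|\le C_1\varepsilon,\qquad|v-\xi'\cdot x|\le\theta^{1+\alpha/2}\varepsilon\quad\text{in }Q_\theta.$$

*Proof. Step 1: the linear estimate.* Let $\mathbf a(t)$ be a measurable matrix with the size and ellipticity bounds that (E) gives for $D_\xi A(0,t,\xi)$ in the stated range of $\xi$. Let $w$ be a continuous distributional solution of $\partial_tw=\mathbf a^{ik}(t)\partial_{ik}w$ in $Q_{1/2}$, with $|w|\le1$. All spatial derivatives of its spatial mollifications solve the same equation. Iterating the energy estimate and using the Sobolev embedding gives
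$$|\nabla w|+|D^2w|+|\partial_tw|\le C_1\quad\text{in }Q_{1/4}.$$
Fix $\theta<1/4$ with $2C_1\theta^2\le\frac12\theta^{3/2}$. If $w(0,0)=0$, then
$$|w-\nabla w(0,0)\cdot x|\le\tfrac12\theta^{1+\alpha/2}\quad\text{in }Q_\theta. \tag{4.6}$$

*Step 2: compactness.* Let $v$ be as in the statement, with $\varepsilon$ small. The function $w=(v-\xi\cdot x)/\varepsilon$ satisfies $|w|\le1$ and $\partial_tw=\operatorname{div}F$, where
$$F=\frac{A(z,\xi+\varepsilon\nabla w)-A(0,t,\xi)}\varepsilon.$$
Consider the shifted function
$$\hat\varphi(z,s)=\frac{s^2}{(1+\varepsilon s)^2}\,\varphi(z,1+\varepsilon s).$$
Logarithmic differentiation shows that $\hat\varphi$ satisfies (G) with exponents $\hat p=\min\{p,2\}$ and $\hat q=\max\{q,2\}$. It satisfies (A1) by $(\mathrm H_\delta)$, since $\delta\le1/2$. The constants do not depend on $\varepsilon$, and $w$ has finite $\hat\varphi$-energy.

By $(\mathrm H_\delta)$, $|A(z,\xi)-A(0,t,\xi)|\le C\delta^\alpha\le C\varepsilon^2$. Also $|\xi|+|\xi+\varepsilon\nabla w|\approx1+\varepsilon|\nabla w|$. So (4.1) shows that $(w,F)$ satisfies (S) for $\hat\varphi$, with a constant independent of $\varepsilon$. Theorem B and (2.4) give, for a fixed $\hat\gamma>0$,
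$$\|w\|_{C^{0,\hat\gamma}(Q_{1/2})}+\iint_{Q_{1/2}}\hat\varphi(z,|\nabla w|)\le C. \tag{4.7}$$

*Step 3: linearization.* Put $\mathbf a(t)=D_\xi A(0,t,\xi)$, and let $1\le N\le1/(16\varepsilon)$. Where $|\nabla w|\le N$, conditions $(\mathrm H_\delta)$ and (E) give
$$|F-\mathbf a\nabla w|\le C\delta^\alpha/\varepsilon+C\varepsilon N^2\le C\varepsilon N^2.$$
Where $|\nabla w|>N$, we have $|F|+|\nabla w|\le CN^{1-\hat p}\hat\varphi(z,|\nabla w|)$. By (4.7),
$$\|F-\mathbf a\nabla w\|_{L^1(Q_{1/2})}\le C\big(\varepsilon N^2+N^{1-\hat p}\big). \tag{4.8}$$
With $N=\varepsilon^{-1/4}$, the right side tends to $0$ as $\varepsilon\to0$.

*Step 4: conclusion.* Suppose the lemma fails, with these $\theta$ and $C_1$, along a sequence $\varepsilon_j\to0$. By (4.7), after passing to a subsequence, $w_j\to w$ uniformly in $Q_{1/2}$ and $\mathbf a_j\to\mathbf a$ weakly-$*$ in $L^\infty$. The matrices do not depend on $x$. So for $\zeta\in C_c^\infty(Q_{1/2})$,
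$$\iint\mathbf a_j\nabla w_j\cdot\nabla\zeta=-\iint w_j\,\mathbf a_j^{ik}\partial_{ik}\zeta\longrightarrow-\iint w\,\mathbf a^{ik}\partial_{ik}\zeta.$$
Together with (4.8), this shows that $w$ solves the equation of Step 1. By (4.6), the vector $\xi_j'=\xi_j+\varepsilon_j\nabla w(0,0)$ has the required properties for large $j$. This is a contradiction. ∎

### 4.5. The iteration

Fix $\varepsilon\le\min\{\varepsilon_0,2^{-q-2}\}$ so small that $C_1\varepsilon\sum_{i\ge0}\theta^{i\alpha/2}\le1/8$. Then fix $\delta\le\delta_0(\varepsilon)$ with $\delta^\alpha\le\varepsilon^2$. Put $\rho_1=2^{-q}\rho_0(\varepsilon)$.

**Lemma 4.4.** *If $v\in\mathcal S(\delta)$ and $|v|\le1$, then at least one of the following holds.*

*(i) For some $r\in[\rho_1,\frac18]$, we have $v_{r,1/2}\in\mathcal S(\delta)$ and $|v_{r,1/2}|\le1$.*

*(ii) For some $|\xi_\infty|\le C_0+1$, we have $|v(x,0)-\xi_\infty\cdot x|\le C|x|^{1+\alpha/2}$ in $B_1$.*

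*Proof.* Take $\rho$ and $\xi$ from Lemma 4.2.

Suppose $|\xi|\le1/4$, and let $r=2^{-q}\rho$. Since $\varphi(0,t,\frac12)\ge2^{-q}$, the cylinder $Q(r,r/2)$ has height at most $2^{q-2}r^2\le\rho^2$. So it lies in $Q_\rho$, and on it $|v|\le r/4+\varepsilon\rho\le r/2$. By (4.2), (i) holds.

Suppose $|\xi|>1/4$. Put $\xi_0=\xi$ and $\varepsilon_i=\theta^{i\alpha/2}\varepsilon$. By (4.2), $v_{\theta^i\rho,1}\in\mathcal S(\theta^i\delta)$, and $(\theta^i\delta)^\alpha\le\varepsilon_i^2$. Lemma 4.3 inductively gives vectors $\xi_i$ with
$$|v_{\theta^i\rho,1}-\xi_i\cdot x|\le\varepsilon_i\ \text{ in }Q_1,\qquad|\xi_{i+1}-\xi_i|\le C_1\varepsilon_i.$$
The choice of $\varepsilon$ keeps $\frac18\le|\xi_i|\le C_0+1$, so the induction continues indefinitely. The limit $\xi_\infty$ satisfies (ii) for $|x|<\rho$. For $|x|\ge\rho\ge\rho_0$, the estimate is trivial. ∎

*Proof of Theorem C.* By Theorem B there is $r_0\le\min\{\delta,d/(2L)\}$, depending only on the stated quantities, such that for every $z_0\in D_d$,
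$$|u-u(z_0)|\le\delta\quad\text{in }B_{r_0}(x_0)\times(t_0-Lr_0,t_0].$$
Put $\lambda_0=\delta/r_0\ge1$. By (3.2) and (4.2), the function $v_0=u_{r_0,\lambda_0}$ lies in $\mathcal S(\delta)$ and satisfies $|v_0|\le1$. The smallness here comes from the continuity of $u$, which is why the endpoint $q=p+\alpha$ is allowed in Theorem A.

Apply Lemma 4.4 repeatedly, as long as (i) holds. This produces $v_j\in\mathcal S(\delta)$ with $|v_j|\le1$ and
$$v_j(y,0)=\frac{u(x_0+r_jy,t_0)-u(z_0)}{\lambda_jr_j},\qquad\lambda_j=2^{-j}\lambda_0,\qquad\rho_1\le\frac{r_{j+1}}{r_j}\le\frac18.$$
Choose $\gamma_1\in(0,\alpha/2]$ with $\rho_1^{\gamma_1}\ge1/2$. Then $\lambda_j\le\lambda_0(r_j/r_0)^{\gamma_1}$.

If the process never stops, put $\xi(z_0)=0$. If it stops at an index $J$, then (ii) holds for $v_J$, and we put $\xi(z_0)=\lambda_J\xi_\infty$. In both cases, for $|x-x_0|<r_0$,
$$|u(x,t_0)-u(z_0)-\xi(z_0)\cdot(x-x_0)|\le C\lambda_0r_0^{-\gamma_1}|x-x_0|^{1+\gamma_1}. \tag{4.9}$$
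Indeed, if $r_{j+1}\le|x-x_0|<r_j$, the left side is at most $C\lambda_jr_j$, because $|v_j|\le1$ and $|\xi(z_0)|\le C\lambda_j$. If $|x-x_0|<r_J$, it is at most $C\lambda_Jr_J(|x-x_0|/r_J)^{1+\gamma_1}$, by (ii).

Thus $\nabla u(z_0)=\xi(z_0)$ exists at every point of $D_d$, and $|\nabla u|\le C\lambda_0$ there.

Finally, let $z,z'\in D_d$. Compare $\nabla u$ at both points with spatial difference quotients of step $\ell<r_0$. By (4.9) and Theorem B on $D_{d/2}$,
$$|\nabla u(z)-\nabla u(z')|\le C\big(\ell^{\gamma_1}+\ell^{-1}|z-z'|^{\gamma_0}\big),$$
where $C$ now depends also on $d$ and $\|u\|_\infty$. Take $\ell=|z-z'|^{\gamma_0/2}$ if this is less than $r_0$, and use the gradient bound otherwise. This proves the theorem with $\gamma=\gamma_0\gamma_1/2$. ∎
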